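\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\St}{\mathbf{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|_{\gamma}}

\title{Boltzmann Equation and Hard Sphere Gas beyond the Leading Order: Choh--Uhlenbeck Correction and Logarithmic Terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the first density correction to the Boltzmann equation from the dynamics of hard spheres of diameter $\eps$, in the Boltzmann--Grad scaling and for short times. In three dimensions the correction has order $\eps$ and is driven by the Enskog term and the three-body integral of Choh and Uhlenbeck. The remainder is $O(\eps^2|\log\eps|)$, and this order is attained. In two dimensions the correction has order $\eps|\log\eps|$ and is driven by an explicit ring operator, which we show is not zero. Hence in both dimensions the one-particle distribution has in general no expansion in powers of the density. The proof rests on the homogenization of velocities by the geometry of collisions.
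\end{abstract}

\tableofcontents

\section{Introduction}
The Boltzmann equation
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=\Q(f,f)
\end{equation}
governs a gas whose molecules fill a vanishing fraction of space. In a real gas this fraction is small but positive, and finding the terms that follow Boltzmann's is a classical problem of kinetic theory.

In physics, Bogoliubov \cite{Bog} proposed an expansion in powers of the density. Choh and Uhlenbeck \cite{CU} computed its first term, which contains an integral over the motions of three molecules. It was then discovered that the coefficients diverge, starting with the three-body term in two dimensions and the four-body term in three, and logarithms of the density were predicted in their place \cite{DC,KO,Sen,Wei}. See \cite{DBK} for a modern account. These computations are formal.

In mathematics, Lanford \cite{Lan} derived \eqref{eq:B} from hard spheres for short times. Error bounds by powers of the diameter, or by powers with logarithmic losses, are obtained in \cite{GST,BGS,BGSS1}. Pulvirenti and Simonella \cite{PS} bound the correlation errors and compare the gas with the Enskog equation. The limiting cumulants at macroscopic distances are found in \cite{BGSS2}. The derivation now holds for long times \cite{DHM,DJW}, and for short times with singular data \cite{Qi}. To our knowledge, no earlier work identifies the term after $f$ in the one-particle distribution, or proves that a logarithm is present.

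In this paper we do both. Our main tool comes from Qi \cite{Qi}: in Carleman's variables, a velocity produced by a collision is a free variable, and the rest of the collision is an integral over a hyperplane. In \cite{Qi} this smooths singular data. We use it to integrate over the thin sets of velocities that lead to a recollision, with no logarithmic loss in three dimensions, and to compute their limit. We also borrow from \cite{Qi} the norm
\[
\|g\|_\gamma:=\int_{\R^d}\sup_{x\in\R^d}|g(x,v)|\,e^{\gamma|v|^2}dv .
\]

\textit{For the kinetic equation,} let $d\in\{2,3\}$ and $(\St_tg)(x,v):=g(x-tv,v)$. The scattering of $(v,v_*)$ with angle $\omega\in\mathbb S^{d-1}$ is
\[
v'=v+((v_*-v)\cdot\omega)\omega,\qquad v_*'=v_*-((v_*-v)\cdot\omega)\omega .
\]
Both $v'$ and $v_*'$ lie on the sphere $\mathtt S_{v,v_*}$ with diameter $[v,v_*]$. We write $u:=v_2-v_1$ and call $(v_1,v_2,\omega)$ \emph{incoming} if $\omega\cdot u<0$. For a function $G(x,v_1,v_2,\omega)$ of incoming triples, define
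\begin{gather*}
\cC[G](x,v):=\int((v_*-v)\cdot\omega)_+\big(G(x,v',v_*',\omega)-G(x,v,v_*,-\omega)\big)\,d\omega\,dv_*,\\
\tn{G}:=\int_{\omega\cdot u<0}|\omega\cdot u|\,\sup_x|G|\;e^{\gamma(|v_1|^2+|v_2|^2)}\,d\omega\,dv_1dv_2 .
\end{gather*}
Scattering preserves energy and measure, so $\|\cC[G]\|_\gamma\le2\tn G$. The collision operator and the Enskog term are
\[
\Q(g,h):=\cC[g(x,v_1)h(x,v_2)],\qquad \mathcal E[g]:=\cC[g(x,v_1)\,\omega\cdot\nabla_xg(x,v_2)].
\]

\textit{For the particle system,} we take elastic hard spheres of diameter $\eps$ in $\R^d$, with the grand canonical initial density
\[
\frac1{\mathcal Z}\frac{\mu^N}{N!}\,\one_{\mathcal D_N}\prod_{i\le N}f^0(x_i,v_i),\qquad \mathcal D_N:=\{|x_i-x_j|>\eps\text{ for }i\neq j\},\qquad\mu:=\eps^{1-d}.
\]
The reduced density is $\mu\eps^d=\eps$. Let $F_k(t)$ be the $k$-point correlation function divided by $\mu^k$. We assume throughout that
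\begin{equation}\label{eq:H}
0\le f^0\in L^1\cap C^2(\R^{2d}),\qquad|D^jf^0(x,v)|\le C_0e^{-\beta|v|^2}\quad(j=0,1,2).
\end{equation}
We set $\rho^0:=\int f^0dv$ and $L:=|\log\eps|$, and $f$ is the solution of \eqref{eq:B} with data $f^0$.

\subsection{The Three-body Kernel and the Ring Kernel}

\begin{definition}\label{def:event}
\textup{\textbf{[Three-body event]}} Consider balls of diameter $1$ moving backward in time, so that a free flight is $s\mapsto x-sv$. An event is a parameter $\theta=(v_1,v_2,\omega,a,s,\nu,v_3)$, read as follows.
\begin{itemize}
\item At time $0$ the \emph{roots} $1$ and $2$ are at $0$ and $\omega$, and $(v_1,v_2,\omega)$ is incoming.
\item At time $s>0$, ball $3$ is created with velocity $v_3$ at $x_a(s)+\nu$, where $a\in\{1,2\}$ and $|\nu|=1$. Set $B:=\nu\cdot(v_3-v_a)$. If $B>0$, the pair $(v_a,v_3)$ is scattered with angle $\nu$. The three velocities just after time $s$ are denoted by $w^I$.
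\item $\sigma\in[s,\infty]$ is the first time at which ball $a$ or ball $3$, flying freely, is at distance $\le1$ from the other root.
\item If $s<\sigma<\infty$, let the three balls follow the backward hard sphere flow. Then $\tau\geq\sigma$ is the time of their last collision and $w^J$ denotes their final velocities. If $\sigma=s$, we set $\tau:=\sigma$ and omit all terms involving $w^J$.
\end{itemize}
For $0<R\le\infty$, the \emph{three-body kernel} of $g=g(v)$ is
\[
\cG_R[g](v_1,v_2,\omega):=\sum_{a=1,2}\int_{\sigma\le R,\ \sigma<\infty}B\,\big(\one_{\sigma>s}\,g^{\otimes3}(w^J)-g^{\otimes3}(w^I)\big)\,ds\,d\nu\,dv_3 .
\]
\end{definition}

The flow is well defined outside a null set \cite{Alex}, and the number of its collisions is bounded by an absolute constant \cite{BFK}. For $d=3$ the integral $\cG_\infty$ converges absolutely (Lemma \ref{lem:tube}), and $\cC[\cG_\infty[g]]$ is the Choh--Uhlenbeck term, written as an integral over collision sequences.

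\begin{definition}\label{def:ring}
\textup{\textbf{[Ring kernel]}} Let $\pi$ denote Lebesgue measure on a hyperplane, and let $c_2=2$ and $c_3$ be the area of the unit disc. Set
\begin{align*}
k_g(v,w)&:=\int_{v+(w-v)^\perp}\Big(|w-v|^{2-d}+\frac{|p-v|^{3-d}}{|w-v|}\Big)g(p)\,d\pi(p)-c_d|w-v|\,g(v),\\
D_g(w,v)&:=\int((w-v)\cdot\eta)_+\big(g(w')g(v')-g(w)g(v)\big)\,d\eta,
\end{align*}
where $(w',v')$ is the scattering of $(w,v)$ with angle $\eta$. With $w_\lambda:=v_2+\lambda(v_2-v_1)$, define
\[
\cR[g](v_1,v_2):=\int_0^\infty(1+\lambda)^{d-2}\,k_g(v_1,w_\lambda)\,D_g(w_\lambda,v_2)\,d\lambda+(v_1\leftrightarrow v_2),\qquad\cK[g]:=\cC[\cR[g]].
\]
\end{definition}

When $g$ also depends on $(t,x)$, these kernels act at fixed $(t,x)$.

\subsection{Statement of Main Results}
The constants $T,\gamma,C>0$ below depend only on $C_0$ and $\beta$, and $\eps$ is small. Equations are understood in mild form.

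\begin{theorem}\label{th:3}
\textup{\textbf{[Choh--Uhlenbeck Correction]}} Let $d=3$, and let $f_1$ solve
\[
\partial_tf_1+v\cdot\nabla_xf_1=\Q(f,f_1)+\Q(f_1,f)+\mathcal E[f]+\cC[\cG_\infty[f]],\qquad f_1(0)=-|B(0,1)|\,\rho^0f^0 .
\]
Then
\begin{equation}\label{eq:main3}
\sup_{t\le T}\|F_1(t)-f(t)-\eps f_1(t)\|_\gamma\le C\eps^2L .
\end{equation}
\textup{\textbf{[Logarithm at Second Order]}} For every $t\in(0,T]$,
\begin{equation}\label{eq:log3}
\limsup_{\eps\to0}\Big\|\frac{F_1(t)-f(t)-\eps f_1(t)}{\eps^2L}+\St_t\cK[f^0]\Big\|_\gamma\le Ct .
\end{equation}
\end{theorem}

\begin{theorem}\label{th:2}
\textup{\textbf{[Logarithm at First Order]}} Let $d=2$, and let $f_1$ solve
\[
\partial_tf_1+v\cdot\nabla_xf_1=\Q(f,f_1)+\Q(f_1,f)+\cK[f],\qquad f_1(0)=0 .
\]
Then $\sup_{t\le T}\|F_1(t)-f(t)-\eps Lf_1(t)\|_\gamma=o(\eps L)$. Moreover $\|f_1(t)-t\St_t\cK[f^0]\|_\gamma\le Ct^2$.
\end{theorem}

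\begin{proposition}\label{prop:nonzero}
For $d=2$ and for $d=3$, there is $0\le g\in C_c^\infty(\R^d)$ with $\cK[g]\neq0$.
\end{proposition}

Take $f^0=\chi(x)g(v)$ with $0\le\chi\in C^\infty_c$, $\chi\ne0$, and any small $t>0$. Since $\St_t$ preserves $\|\cdot\|_\gamma$, the difference $F_1-f$ has exact order $\eps L$ in two dimensions, and $F_1-f-\eps f_1$ has exact order $\eps^2L$ in three. The expansion in powers of the density therefore fails at the orders predicted in \cite{DC}.

Our results are limited to short times and smooth data. In three dimensions we determine the coefficient of $\eps^2L$ only up to $O(t)$. The part that we identify is due to the slow convergence of $\cG_R$ as $R\to\infty$. The four-body contribution predicted in \cite{DC} is bounded, but not computed.

\subsection{Idea of the Proof of Main Results}
The equation for $F_1$ involves $F_2$ only on incoming contacts, so we must compute $F_2-F_1\otimes F_1$ there. As in \cite{PS}, we compare the backward histories of two particles when they interact and when they ignore each other. The two agree until the histories touch, and this needs at least one more particle.

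The simplest case explains the orders. Take an event with $a=1$, and let $w$ be the velocity of the ball that reaches root $2$ at time $\sigma=s+r$. That ball starts at $x_1(s)+\xi'$ with $|\xi'|\le1$. At time $s+r$ the vector joining it to root $2$ is
\begin{equation}\label{eq:rel}
\xi-su+r(w-v_2)=\xi+sv_1+rw-\sigma v_2,\qquad\xi:=\omega-\xi' .
\end{equation}
So $v_2$ is within $3/\sigma$ of the segment $[v_1,w]$, which has probability of order $\sigma^{1-d}$. This is integrable in time for $d=3$, with a tail $1/R$. For $d=2$ it diverges like $\log R$. The available time is $R=t/\eps$. This count is the heuristic of \cite{DC}.

To make it a proof, Section \ref{sec:homog} replaces correlation functions by products of $f$, with a pointwise error. Section \ref{sec:three} studies the three-body events. Section \ref{sec:contact} removes the histories with more particles, and Section \ref{sec:proof} concludes.

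\paragraph{Constants.} The constants $C$ (large) and $b,\gamma,T\in(0,1)$ (small) depend on $C_0,\beta$ and are changed finitely many times. We take $\gamma$ small compared with $b$, and choose $T$ last. Polynomial factors in the velocities are absorbed by lowering $b$.

\section{Series Expansion and Basic Estimates}\label{sec:series}

Fix $k$ roots $Z=(x_i,v_i)_{i\le k}$ and a time $t$. A \emph{history} with $n$ creations is a list $(a_j,s_j,\nu_j,v_{k+j})_{j\le n}$ with $0<s_1<\dots<s_n<t$ and $a_j<k+j$. The particles follow the backward hard sphere flow. At backward time $s_j$, particle $k+j$ is created at $x_{a_j}+\eps\nu_j$ with velocity $v_{k+j}$. The new pair is scattered if
\[
B_j:=\nu_j\cdot(v_{k+j}-v_{a_j}(s_j))
\]
is positive. Let $Z(s)$ be the configuration at backward time $s$. We use Lanford's expansion \cite{Lan,Spo,Sim,PS}: for almost every $Z$,
\begin{equation}\label{eq:series}
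F_k(t,Z)=\sum_{n\ge0}\sum_{a_1,\dots,a_n}\int\prod_{j\le n}B_j\;F^0_{k+n}(Z(t))\prod_{j\le n}ds_j\,d\nu_j\,dv_{k+j},\qquad F^0_k:=F_k(0).
\end{equation}
The integrand is $0$ if two particles overlap or a multiple collision occurs. We take \eqref{eq:series} as the definition of $F_k$ at every $Z$. The product $f^{\otimes k}(t)$ is given by the same series, with $\eps=0$, no collisions other than the creations, and $(f^0)^{\otimes(k+n)}$ in place of $F^0_{k+n}$.

We write $\sum\!\int$ for the sum and the integral over histories with a given number of creations. Summing over everything after a backward time $s$ reproduces the correlation function at $(t-s,Z(s))$. Let $E:=\sum_{i\le k+n}|v_i|^2$, where the $v_i$ are the parameters above. It equals the sum of the squared velocities after the last creation, and bounds that sum at earlier times. Let $E_0$ be the part due to the roots.

\begin{lemma}\label{lem:basic}
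For every $b>0$, the histories with $n$ creations before time $\varrho$ satisfy
\[
\sum\!\int\prod_{j\le n}|B_j|\,e^{-bE}\le C_b^k(C_b\varrho)^ne^{-bE_0/2}.
\]
The same holds for $\eps=0$, and when the descendants of different roots ignore each other.
\end{lemma}
\begin{proof}
We have $\sum_{a_j}|B_j|\le(1+|v_{k+j}|)W$ with $W:=2(k+n+E)$. Sum over $a_n,\dots,a_1$ in this order. The times give $\varrho^n/n!$, and $W^n/n!\le(8/b)^ne^{b(k+n+E)/4}$. The remaining integrals are Gaussian.
\end{proof}

\begin{lemma}\label{lem:init}
We have $F^0_k=\one_{\mathcal D_k}(f^0)^{\otimes k}P(X)$, where $X=\{x_1,\dots,x_k\}$, $0\le P\le1$, $1-P(X)\le Ck\eps$, and
\begin{equation}\label{eq:P}
P(X)=1-\mu\int_U\rho^0+O(k^2\eps^2),\qquad U:=\bigcup_iB(x_i,\eps).
\end{equation}
If $X$ is split into $X'$ and $X''$, then
\begin{equation}\label{eq:PP}
|P(X)-P(X')P(X'')|\le Ck^2\eps^2+Ck\eps\,\one_{\operatorname{dist}(X',X'')\le2\eps}.
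\end{equation}
\end{lemma}
\begin{proof}
By the form of the initial law, $P(X)$ is the probability that the number $N_U$ of centers in $U$ is zero. Hence $F^0_k\le(f^0)^{\otimes k}$, which gives $\mathbb EN_U\le Ck\eps$ and $\mathbb EN_U(N_U-1)\le Ck^2\eps^2$. In particular $1-P\le Ck\eps$, and so $\mathbb EN_U=\mu\int_U\rho^0+O(k\eps^2)$. Bonferroni's inequalities give \eqref{eq:P}. If $\operatorname{dist}(X',X'')>2\eps$, the integral over $U$ is additive, and \eqref{eq:PP} follows. Otherwise use $1-P\le Ck\eps$.
\end{proof}

For $\varrho\le t\le T$, the two lemmas give
\begin{gather}
|F_k(t,Z)|+|f^{\otimes k}(t,Z)|\le C^ke^{-bE_0},\label{eq:apriori}\\
|F_k(t,Z)-F_k(t-\varrho,Z(\varrho))|\le C^k\varrho\,e^{-bE_0},\label{eq:short}\\
|f|+|\partial_tf|+|\nabla_{x,v}f|+|\nabla_x^2f|\le Ce^{-b|v|^2}.\label{eq:reg}
\end{gather}
In \eqref{eq:short}, $Z(\varrho)$ is the flow without creation, and the difference consists of the histories with a creation before $\varrho$. For \eqref{eq:reg}, translating all positions or all velocities leaves the $B_j$ unchanged, so the derivatives in $(x,v)$ fall on $f^0$. The bound on $\partial_tf$ then follows from \eqref{eq:B}.

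\section{Homogenization by Collisions and the Pointwise Error}\label{sec:homog}

Consider a creation $(\nu,v_*)$ on a particle with velocity $v$, and let $B=\nu\cdot(v_*-v)$. The \emph{new velocities} are $v'$ and $v_*'$ if $B>0$, and $v_*$ alone if $B<0$.

\begin{lemma}\label{lem:homog}
\textup{\textbf{[Homogenization]}} Let $w$ be one of the new velocities. For $b>0$ and $\phi\ge0$, uniformly in $v$,
\[
\int|B|\,e^{-b(|v|^2+|v_*|^2)}\phi(w)\,d\nu\,dv_*\le C_b\int\frac{\phi(w)}{|w-v|}\,e^{-b|w|^2/2}\,dw .
\]
\end{lemma}
\begin{proof}
For $B<0$, integrate over $\nu$. For $B>0$, let $p$ be the other new velocity, so that $|v|^2+|v_*|^2=|w|^2+|p|^2$. By Lemma \ref{lem:carleman}, $B\,d\nu\,dv_*\le(1+|v_*-v|)\,|w-v|^{-1}d\pi(p)\,dw$. Half of the Gaussian absorbs $1+|v_*-v|$. The integral of $e^{-b|p|^2/2}$ over a hyperplane is bounded.
\end{proof}

Let $\alpha:=1$ if $d=3$ and $\alpha:=1/3$ if $d=2$. For a list of velocities, or a configuration, set
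\[
\Phi:=1+\sum_{i<j}|v_i-v_j|^{-\alpha}.
\]

\begin{proposition}\label{prop:point}
Let $k\le3$, and assume that the free backward flights of $Z$ stay at mutual distance $>\eps$ at all positive times. Then, for $t\le T$,
\[
|F_k(t,Z)-f^{\otimes k}(t,Z)|\le C\eps^\alpha\,\Phi(Z)\,e^{-bE_0}.
\]
\end{proposition}
\begin{proof}
\textit{Step 1: Reduction to the first bad creation.}
Call a creation \emph{bad} if, when all particles then present are continued freely, two of them come within distance $\eps$, apart from the contact of the creation itself. Compare the two series history by history.

If no creation is bad, both have the same velocities and the same $B_j$, and positions differ by at most $n\eps$. By \eqref{eq:H} and Lemmas \ref{lem:basic} and \ref{lem:init}, these histories contribute at most $C\eps e^{-bE_0}$ to the difference.

Otherwise let $c$ be the first bad creation. In each series, sum over the later creations and use \eqref{eq:apriori}. It remains to bound $\sum_{c\geq1}C^cI_c$, where
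\[
I_c:=\sum\!\int\prod_{j\le c}|B_j|\,e^{-bE}\,\one_{c\text{ is the first bad creation}}.
\]

\textit{Step 2: Integration of the bad creation.}
Let $a=a_c$. The old flights do not meet, and the two particles of the creation separate. So a flight with a new velocity $w$, starting within $\eps$ of $x_a$, reaches an old flight $i\ne a$. Let $D:=|x_a(s_c)-x_i(s_c)|$. If $D\ge4\eps$, then $w$ lies in a cone with vertex $v_i$, axis $x_a-x_i$ and aperture $C\eps/D$. This cone does not depend on $(\nu_c,v_{k+c})$, and its Gaussian measure is at most $C(1+|v_i|)^{d-1}(\eps/D)^{d-1}$.

Apply Lemma \ref{lem:homog}, and then H\"older's inequality with $|w-v_a|^{-1}$ in $L^{5/2}_{\rm loc}(\R^3)$ or in $L^{3/2}_{\rm loc}(\R^2)$. The integral over $(\nu_c,v_{k+c})$ gains the factor
\[
\min(1,\eps/D)^{6/5}\quad(d=3),\qquad\min(1,\eps/D)^{1/3}\quad(d=2).
\]
After time $s_{c-1}$, particles $a$ and $i$ fly freely, so $D\ge|v_a-v_i|\,|s_c-\bar s|$ for some $\bar s\in\R$. The integral over $s_c$ is therefore at most $C\eps^\alpha|v_a-v_i|^{-\alpha}$. Summing over $a$ and $i$,
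\[
I_c\le C\eps^\alpha\sum\!\int\prod_{j<c}|B_j|\,e^{-bE}\,\Phi(Z(s_{c-1})),
\]
where the integral is over $c-1$ creations, none of them bad, and $s_0:=0$.

\textit{Step 3: Integration of the singular weight.}
We have $\Phi(Z(s_{c-1}))\le\Phi(Z)+\sum_{l<c}\Phi_l$. Here $\Phi_l$ collects the pairs present just after creation $l$ that contain one of its new velocities. For the term $\Phi_l$, first integrate the creations after $l$ by Lemma \ref{lem:basic}. Next integrate creation $l$, with parent velocity $v$. For a pair made of a new velocity $w$ and an old one $v_i$, Lemma \ref{lem:homog} gives
\[
\int|w-v|^{-1}|w-v_i|^{-\alpha}e^{-b|w|^2}dw\le C,
\]
because $1+\alpha<d$. For the pair of two new velocities, $|B_l|\,|v'-v_*'|^{-\alpha}\le1+|B_l|$. Finally integrate the creations before $l$ by Lemma \ref{lem:basic}. We obtain $I_c\le C^cT^{c-1}\eps^\alpha\Phi(Z)e^{-bE_0}$, and the sum over $c$ converges for small $T$.
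\end{proof}

\section{Analysis of Three-body Events}\label{sec:three}

In this section the diameter is $1$, $E=|v_1|^2+|v_2|^2+|v_3|^2$, and $b>0$ is arbitrary. On the events with $\sigma<\infty$ we put the measure
\[
\m(d\theta):=|\omega\cdot u|\,|B|\,e^{-bE}\,d\theta .
\]

\begin{lemma}\label{lem:tube}
For fixed $s$ and $R\ge0$, the integral of $e^{-bE}\one_{R\le\sigma<\infty}$ over all the other variables is at most $C\max(1,s,R)^{1-d}$. Consequently
\[
\m(\sigma\le1)\le C,\qquad\m(R<\sigma\le2R)\le CR^{2-d}\quad(R\ge1).
\]
If $d=3$, then also $\m(\sigma\ge R)\le C/R$ and $\int(1+|v_3-v_a|^{-1})\,d\m\le C$.
\end{lemma}
\begin{proof}
By symmetry take $a=1$. By \eqref{eq:rel}, $v_2$ is within $3/\max(s,R)$ of a line through $v_1$ and a new velocity. This line does not depend on $v_2$. Integrating $v_2$ first gives the first claim. The others follow by integrating over $s\le\sigma$, with $|B|\le|v_3-v_a|$ for the last one.
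\end{proof}

\subsection{Long Events and the Ring Kernel}

Call an event \emph{exceptional} if $\sigma=s$, if $\tau>\sigma$, or if $B>0$ and one of the following holds.
\begin{itemize}
\item[(a)] When the scattering at time $\sigma$ is omitted and the balls fly on freely, another pair comes into contact.
\item[(b)] When the three flights of the interval $(0,s)$, ball $3$ having velocity $v_3$, are prolonged to negative times, with or without scattering of the roots at time $0$, ball $3$ meets a root at a negative time.
\end{itemize}
Let $\m_R$ be the restriction of $R^{d-2}\m$ to $\{R<\sigma\le2R\}$.

\begin{lemma}\label{lem:ring}
As $R\to\infty$, the following hold.
\begin{itemize}
\item[\textup{(i)}] The $\m_R$-measure of the exceptional events tends to $0$. Moreover
\[
\lim_{A\to\infty}\limsup_{R\to\infty}\m_R\big(\Phi(w^J)+|v_3-v_a|^{-\alpha}>A\big)=0.
\]
\item[\textup{(ii)}] Uniformly over the functions $g(x,v)$ with $|g|+|\nabla_vg|\le Ce^{-b|v|^2}$, in the norm $\tn{\cdot}$,
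\[
\frac{\cG_R[g]}{\log R}\to\cR[g]\quad(d=2),\qquad R\,(\cG_\infty[g]-\cG_R[g])\to\cR[g]\quad(d=3).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Take $a=1$; the case $a=2$ gives the symmetric term.

\textit{Step 1: Truncation.}
By Lemma \ref{lem:tube}, the events with $s\le\delta R$, or $|u|\le\delta$, or $E\ge1/\delta$ have $\m_R$-measure $O(\delta)$. We discard them, and let $\delta\to0$ at the end. For large $R$ this removes the case $\sigma=s$.

\textit{Step 2: Geometric change of variables.}
Let $w$ be the velocity of the ball that first reaches root $2$, and $p$ that of the other ball of the pair $\{1,3\}$. If $B<0$, then $w=v_3$ and $p=v_1$, and we keep $\nu$ as a variable. If $B>0$, there are two choices for the ball, and in each we use Lemma \ref{lem:carleman}. It makes $w$ a free variable, with $p\in v_1+(w-v_1)^\perp$. The three cases together turn $B\,g(p)\,d\nu\,dv_3$ into $k_g(v_1,w)\,dw$. Now write
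\[
s=R\hat s,\qquad w=v_2+\lambda u+\vartheta/R\quad(\vartheta\perp u),\qquad ds\,dw=R^{2-d}|u|\,d\hat s\,d\lambda\,d\vartheta,
\]
and identify $(w-v_1)^\perp$ with $u^\perp$ by a rotation tending to the identity. The vector \eqref{eq:rel} equals
\[
\xi+(r\lambda-s)u+r\vartheta/R .
\]
It has length $1$ for some $r\le2R$. On the truncated set, this keeps $\lambda$ in a compact subset of $(0,\infty)$ and $\vartheta$ in a bounded set. Also $|w-v_1|\ge\delta$. So all variables and all densities are bounded, and dominated convergence applies.

\textit{Step 3: The limit.}
Fix the new variables and let $R\to\infty$. Then $w\to w_\lambda$, and $\xi$ tends to a limit independent of $\vartheta$, whose component orthogonal to $u$ we call $\xi^\perp$. The impact parameter tends to $y:=\xi^\perp+\hat s\vartheta/\lambda$. For large $R$ the contact occurs if $|y|<1$, and does not occur if $|y|>1$. Its time satisfies $\sigma/R\to\hat\sigma:=\hat s(1+\lambda)/\lambda$. In terms of the collision angle $\eta$, we have $\lambda|u|\,dy=((w_\lambda-v_2)\cdot\eta)_+d\eta$. Hence
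\begin{equation}\label{eq:jac}
|u|\,d\hat s\,d\lambda\,d\vartheta=(1+\lambda)^{d-2}\,\hat\sigma^{1-d}\,((w_\lambda-v_2)\cdot\eta)_+\,d\hat\sigma\,d\lambda\,d\eta .
\end{equation}

\textit{Step 4: Absence of other contacts.}
Divide space and time by $R$, so that the balls become points. Suppose that a flight of velocity $u_0$ joins two distinct space-time points, and that flights of velocities $u_1$ and $u_2$ pass through the first and the second point. If $u_0,u_1,u_2$ are not collinear, the last two flights stay a positive distance apart, and this persists under perturbation. We apply this three times.
\begin{itemize}
\item A collision after $\sigma$ requires $w'$ or $v_2'$ to lie on the line through $w$ and $p$. This line meets $\mathtt S_{w,v_2}$ in at most two points, so it requires $\eta$ to be in a null set.
\item For $B>0$, a contact between root $2$ and the ball of velocity $p$ requires $p$ to lie on the line through $v_1$ and $v_2$. In the limit this means $p=v_1$, a null set. This excludes (a), and shows that the ball of velocity $w$ is indeed the first to reach root $2$.
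\item Case (b) requires $v_2$, or a scattered velocity of a root, to lie on the line through $v_1$ and $v_3=w+p-v_1$. For $v_2$ this again means $p=v_1$. For a scattered velocity it restricts $\omega$ to a null set.
\end{itemize}
Thus almost every parameter gives a non-exceptional event for large $R$. Its final velocities tend to $(w',v_2',p)$, which are almost surely distinct, and $v_3\neq v_1$ in the limit. This proves (i).

The bracket in $\cG_R$ tends to $g(p)\big(g(w')g(v_2')-g(w)g(v_2)\big)$, uniformly in $g$ and $x$. With \eqref{eq:jac} we get
\[
R^{d-2}(\cG_{2R}[g]-\cG_R[g])\to\Big(\int_1^2\hat\sigma^{1-d}d\hat\sigma\Big)\cR[g].
\]
The limit integral converges absolutely, by Lemma \ref{lem:tube} and Fatou's lemma. Summing over dyadic intervals gives (ii).
\end{proof}

The same bounds show that $\cR$, and $\cG_\infty$ when $d=3$, come from trilinear maps that are bounded from the norm $\sup_{x,v}e^{b|v|^2}|g|$ to $\tn{\cdot}$.

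\subsection{Repeated Collisions in Three Dimensions}

\begin{lemma}\label{lem:last}
Let $d=3$. Then
\[
\m(\tau\ge R)\le C/R,\qquad\m(\tau\ge R,\ \tau>\sigma)=o(1/R)\ \text{ as }R\to\infty,\qquad\int\Phi(w^J)\,d\m\le C.
\]
\end{lemma}
\begin{proof}
\textit{Step 1: Shifting along the sequence of contacts.}
For an event with $\sigma>s$, list the contact times
\[
\tau_0=0<\tau_1=s<\tau_2=\sigma<\dots<\tau_n=\tau,\qquad n\le N_0,
\]
where $N_0$ is an absolute constant. All contacts from $\tau_2$ on are true collisions. Consecutive contacts involve different pairs. After relabelling and translation, the three free flights of $(\tau_{j-1},\tau_j)$ are therefore described by an event parameter $\theta_j$. Its roots are the pair in contact at $\tau_{j-1}$, and its creation is the contact at $\tau_j$, with creation time $\tau_j-\tau_{j-1}$. We have $\theta_1=\theta$, and $\theta_j$ has $B>0$ for $j\ge2$. Reading the last interval in the opposite direction, with reversed velocities, gives another parameter $\check\theta_n$.

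Liouville's measure for three free balls, modulo translations in space, is $|\omega\cdot u|\,|B|\,d\theta$ times the Lebesgue measure of the time along the flights. So $|\omega\cdot u|\,|B|\,d\theta$ is the flux measure through either of the two contacts. Scattering and reversal preserve the flux measure and $E$. Hence $\theta\mapsto\theta_j$ and $\theta\mapsto\check\theta_n$ preserve $|\omega\cdot u|\,|B|\,e^{-bE}d\theta$. They are injective once the sign of $B$ and the sequence of pairs are fixed, which leaves finitely many cases.

\textit{Step 2: Tails.}
Events with $\tau=\sigma$ are covered by Lemma \ref{lem:tube}. Let $n\ge3$ and $\tau\ge R$. Choose $j$ with $\tau_j-\tau_{j-1}\ge R/N_0$. Put $\theta^*:=\theta_j$ if $j<n$, and $\theta^*:=\check\theta_n$ if $j=n$. The contact at $\tau_{j+1}$, respectively $\tau_{n-2}$, shows that $R/N_0\le\sigma(\theta^*)<\infty$. Moreover $\theta^*$ is exceptional:
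\begin{itemize}
\item if $j\le n-2$, the contact at $\tau_{j+2}$ gives $\tau(\theta^*)>\sigma(\theta^*)$;
\item if $j=n-1$, the contact at $\tau_{j-2}$ gives (b);
\item if $j=n$, the contact at $\tau_{n-3}$ gives $\tau(\theta^*)>\sigma(\theta^*)$ or (a), according to whether there is scattering at $\tau_{n-2}$.
\end{itemize}
By Step 1, Lemma \ref{lem:tube} and Lemma \ref{lem:ring}(i), summed over dyadic intervals, these events have measure at most $C/R$, and $o(1/R)$ as $R\to\infty$.

\textit{Step 3: Final velocities.}
Up to order, $w^J(\theta)=w^I(\theta_n)$, and the creation time of $\theta_n$ is at most $\tau$. For fixed $\nu$, scattering is an orthogonal map of the velocities. Since $|v|^{-5/2}$ is locally integrable, Step 1 gives $\int_{\tau\le2R}\Phi(w^J)^{5/2}d\m\le CR$. By H\"older's inequality and Step 2,
\[
\int_{R<\tau\le2R}\Phi(w^J)\,d\m\le CR^{2/5}R^{-3/5}.
\]
This is summable over dyadic $R\ge1$, and the part $\tau\le1$ is bounded.
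\end{proof}

\subsection{Proof of Proposition \ref{prop:nonzero}}

\begin{proof}
Take an equilateral triangle of side $2$ in $\R^d$. Let $g_1,g_2,g_3\ge0$ be smooth, with $g_i$ positive at the $i$-th vertex and supported within distance $\zeta$ of it. It is enough to show that the coefficient of $t_1t_2t_3$ in the polynomial $\cK[t_1g_1+t_2g_2+t_3g_3]$ is nonzero. In this coefficient the three factors $g$ sit at three different vertices.

Write $k=k^+-k^-$ and $D=D^+-D^-$ as in Definition \ref{def:ring}. Let $w=w_\lambda$, and let $p$ be the argument of $g$ in $k^\pm$, so that $p=v_1$ in $k^-$. In both cases $p-v_1$ is orthogonal to the line carrying $v_1,v_2,w$ in this order. Hence
\[
(p-v_2)\cdot(w-v_2)=(v_1-v_2)\cdot(w-v_2)<0 .
\]
In the terms containing $D^-$, the points $p,v_2,w$ are near the three vertices. The triangle is acute, so these terms vanish for small $\zeta$.

In the terms containing $D^+$, the pair $(w,v_2)$ is near an antipodal pair of $\mathtt S_{V_1,V_2}$ for some side $[V_1,V_2]$, and $p$ is near the third vertex $V_3$. Let $M$ be the midpoint of that side, so that $|V_3-M|=\sqrt3$.
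\begin{itemize}
\item In $k^+D^+$, the point $v_1$ is the projection of $p$ on a line passing near $M$. So $v_1$ is near $\mathtt S_{M,V_3}$, and $v_2$ is near $\mathtt S_{V_1,V_2}$.
\item In $k^-D^+$, the pair $(v_1,v_2)$ is near $(V_3,V_*)$, where $V_*:=M+(V_3-M)/\sqrt3$.
\end{itemize}
The negative contributions to $\cK$ are the loss part of $\cC$ applied to the first kind of term, and the gain part applied to the second. As $\zeta\to0$, their supports shrink to nine spheres, of diameters $2$, $\sqrt3$ and $\sqrt3-1$.

Let $e$ be a unit vector making a small angle $\varphi\neq0$ with $V_3-M$. Take $v_2=M+e$ and $v_1=M+\sqrt3\cos\varphi\,e$. For every $\zeta$, the term $k^+D^+$ is positive at $w=M-e$, so its integral over $\lambda$ is positive near $(v_1,v_2)$. The gain part of $\cC$ applied to it is then positive near every point of $\mathtt S_{v_1,v_2}\setminus\{v_1,v_2\}$. This sphere has diameter less than $\sqrt3-1$, so it contains such a point outside the nine spheres. For small $\zeta$, the coefficient is positive near that point.
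\end{proof}

\section{Correlation at Contact}\label{sec:contact}

For incoming $(v_1,v_2,\omega)$, define
\[
\Gamma(t,x,v_1,v_2,\omega):=F_2(t,x,v_1,x+\eps\omega,v_2)-F_1(t,x,v_1)F_1(t,x+\eps\omega,v_2).
\]
The product $F_1F_1$ is a sum over the same histories as $F_2$, in which the descendants of the two roots form two \emph{trees} that ignore each other.

\begin{lemma}\label{lem:boost}
Let $\varrho\ge\eps$. Consider two such trees, with $m$ creations in total, all before time $\varrho$. Let $A_\varrho$ be the set of parameters for which they come within $2\eps$ of each other at some time in $[\varrho/2,\varrho]$. Then
\[
\int d\omega\,dv_1dv_2\sum\!\int\prod_{j\le m}|B_j|\,e^{-bE}\,\one_{A_\varrho}\le C(C\varrho)^m(\eps/\varrho)^{d-1}.
\]
\end{lemma}
\begin{proof}
Write the $n_2$ velocity parameters of the second tree as a family of mean zero plus a common vector $h$. Then $E=\hat E+n_2|h|^2$, with $\hat E$ independent of $h$. By Galilean invariance, the $B_j$ do not depend on $h$, and the paths of the second tree are $x_j(s)-sh$, where $x_j$ denotes the path for $h=0$.

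On $A_\varrho$, there are particles $i$ and $j$ in the two trees such that $h$ is within $4\eps/\varrho$ of the curve $s\mapsto(x_j(s)-x_i(s))/s$, for $s\in[\varrho/2,\varrho]$. Speeds are at most $\hat E^{1/2}$, and $|x_j-x_i|\le2s\hat E^{1/2}+(m+1)\eps$. So this curve has length at most $C(m+1+\hat E^{1/2})$. Therefore
\[
\int e^{-bE}\one_{A_\varrho}\,dh\le C(m+2)^3(1+\hat E^{1/2})\Big(\frac\eps\varrho\Big)^{d-1}e^{-b\hat E}\le C^{m+1}\Big(\frac\eps\varrho\Big)^{d-1}\int e^{-bE/2}\,dh .
\]
We conclude by Lemma \ref{lem:basic}.
\end{proof}

\begin{proposition}\label{prop:contact}
Let $\Gamma'(t):=\Gamma(t)-\eps\,\cG_{t/\eps}[f(t)]$. Uniformly in $t\le T$,
\[
\int_0^t\tn{\Gamma'(t')}\,dt'\le
\begin{cases}Ct\,\eps^2L+o(\eps^2L)&\text{if }d=3,\\ o(\eps L)&\text{if }d=2.\end{cases}
\]
\end{proposition}
\begin{proof}
The histories of $F_2$ and of $F_1F_1$ coincide up to the first positive time $s_*$ at which the two trees are within distance $\eps$. The roots separate, so at least one creation occurs in $(0,s_*]$. Write $\Gamma=\Gamma_0+\sum_{m\ge1}\Gamma_m$. Here $\Gamma_0$ collects the histories with no such time in $(0,t]$, and $\Gamma_m$ those with exactly $m$ creations in $(0,s_*]$. Summing over the later creations,
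\begin{equation}\label{eq:Gm}
\Gamma_m=\sum\!\int\prod_{j\le m}B_j\;\one_{s_m\le s_*\le t}\Big(F_{2+m}(t-s_*,Z'\cup Z'')-F_{|Z'|}(t-s_*,Z')\,F_{|Z''|}(t-s_*,Z'')\Big),
\end{equation}
where $Z'$ and $Z''$ are the configurations of the two trees at time $s_*$.

\textit{Step 1: No touch.}
In $\Gamma_0$ the two integrands differ only through the factors $P$. By \eqref{eq:PP} and Lemmas \ref{lem:basic} and \ref{lem:boost},
\[
\tn{\Gamma_0(t)}\le C\eps^2+C\eps\min(1,\eps/t)^{d-1}.
\]
The time integral is $O(\eps^2)$ for $d=3$, and $O(\eps)$ for $d=2$.

\textit{Step 2: At least two creations.}
Bound the bracket in \eqref{eq:Gm} by \eqref{eq:apriori}. Use Lemma \ref{lem:basic} for $s_*\le\eps$, and Lemma \ref{lem:boost} for $s_*\in(\varrho/2,\varrho]$ with $\varrho=2^j\eps\le2T$. This gives
\[
\sum_{m\ge2}\tn{\Gamma_m(t)}\le C\eps^2+C\sum_\varrho\varrho^2(\eps/\varrho)^{d-1},
\]
which is $O(\eps^2L)$ for $d=3$, and $O(\eps)$ for $d=2$.

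\textit{Step 3: One creation.}
After dividing space and time by $\eps$, the histories in $\Gamma_1$ are the three-body events with $\sigma\le t/\eps$. The change of time variable gives a factor $\eps$. If $\sigma=s$, the term $F_3$ vanishes almost surely, because two balls overlap.

Suppose that $\tau\le t/\eps$. Use \eqref{eq:short} to move $F_3$ to the backward time $\eps\tau$. After that time the flights are free, and Proposition \ref{prop:point} replaces $F_3$ by $f^{\otimes3}$. The positions are within $C\eps(1+\tau\sqrt E)$ of $x$, so \eqref{eq:reg} replaces this product by $f(t,x,\cdot)^{\otimes3}(w^J)$. In the same way, $F_2F_1$ is replaced by $f(t,x,\cdot)^{\otimes3}(w^I)$. If $\tau>t/\eps$, we use only \eqref{eq:apriori}. Altogether,
\begin{equation}\label{eq:G1}
\tn{\Gamma_1(t)-\eps\cG_{t/\eps}[f(t)]}\le C\eps\,\m(\sigma\le t/\eps<\tau)+C\eps\int_{\tau\le t/\eps}\min(1,\Lambda)\,d\m,
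\end{equation}
where $\Lambda:=\eps(1+\tau)+\eps^\alpha\big(\Phi(w^J)+|v_3-v_a|^{-\alpha}\big)$.

Let $d=3$. By Lemmas \ref{lem:tube} and \ref{lem:last}, the last term of \eqref{eq:G1} is at most $C\eps^2L$. The time integral of the first term is at most
\[
C\eps^2\int_0^{T/\eps}\m(\tau>R,\ \tau>\sigma)\,dR=o(\eps^2L).
\]

Let $d=2$. Split the range of $\sigma$ into $[0,1]$ and $O(L)$ dyadic intervals $(R,2R]$. Each has $\m$-measure at most $C$. Fix $\delta>0$. By Lemma \ref{lem:ring}(i), there is $A$ such that for all large $R$, outside a set of measure $\delta$, we have $\tau=\sigma$ and $\Lambda\le3\eps R+A\eps^{1/3}$. So for small $\eps$, each interval with $R$ large and $\eps R\le\delta$ contributes at most $C\eps\delta$ to \eqref{eq:G1}. The number of remaining intervals does not depend on $\eps$. Hence \eqref{eq:G1} is $o(\eps L)$, uniformly in $t$.
\end{proof}

\section{Proof of Main Results}\label{sec:proof}

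For $\eps\ge0$, let $\Q_\eps(g,h):=\cC[g(x,v_1)h(x+\eps\omega,v_2)]$. With $\langle v\rangle:=1+|v|$, we have
\begin{equation}\label{eq:bil}
\|\Q_\eps(g,h)\|_\gamma\le C\|\langle v\rangle g\|_\gamma\|\langle v\rangle h\|_\gamma .
\end{equation}

\begin{lemma}\label{lem:linear}
Assume $\|\langle v\rangle g_i(t)\|_\gamma\le A$ for $i=1,2$, and that $AT/\gamma$ is small enough. Then the equation
\[
h(t)=\St_th^0+\int_0^t\St_{t-s}\big(\Q_\eps(h,g_1)+\Q_\eps(g_2,h)+\Sigma\big)(s)\,ds
\]
has a unique solution bounded in $\|\cdot\|_{\gamma/2}$, and $\|h(t)\|_{\gamma/2}\le2\|h^0\|_\gamma+2\int_0^t\|\Sigma(s)\|_\gamma ds$.
\end{lemma}
\begin{proof}
By \eqref{eq:bil}, the linear operator maps $\|\cdot\|_{\gamma''}$ to $\|\cdot\|_{\gamma'}$ with norm at most $CA/(\gamma''-\gamma')$, for $0<\gamma'<\gamma''\le\gamma$. Divide the loss $\gamma/2$ into $n$ equal parts. The $n$-th term of the Neumann series then carries the factor $(CATn/\gamma)^n/n!\le2^{-n}$. Uniqueness follows in the same way, passing from $\gamma/2$ to $\gamma/4$.
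\end{proof}

\begin{proof}[Proof of Theorems \ref{th:3} and \ref{th:2}]
\textit{Step 1: The corrector.}
By \eqref{eq:reg} and the trilinear bounds, the sources in the equations for $f_1$ are bounded in $\|\cdot\|_\gamma$ and Lipschitz under translations in $x$. So $f_1$ exists by Lemma \ref{lem:linear}. Applying that lemma to $f_1(t,\cdot+y,\cdot)-f_1$ shows that this difference is $O(|y|)$. Also, uniformly in $s\le t\le T$,
\begin{equation}\label{eq:Kcont}
\|\St_{t-s}\cK[f(s)]-\St_t\cK[f^0]\|_\gamma\le Cs .
\end{equation}
For $d=2$, we have $\|f_1(t)\|_\gamma\le Ct$. Inserting this and \eqref{eq:Kcont} in the equation gives $f_1(t)=t\St_t\cK[f^0]+O(t^2)$.

\textit{Step 2: The equation for the remainder.}
Splitting \eqref{eq:series} at the first creation gives
\[
F_1(t)=\St_tF_1^0+\int_0^t\St_{t-s}\big(\Q_\eps(F_1,F_1)+\cC[\Gamma]\big)(s)\,ds .
\]
Let $\delta:=\eps$ if $d=3$, and $\delta:=\eps L$ if $d=2$. Set $\tilde f:=f+\delta f_1$ and $h:=F_1-\tilde f$. By \eqref{eq:reg} and Step 1,
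\[
\Q_\eps(\tilde f,\tilde f)=\Q(f,f)+\eps\,\mathcal E[f]+\delta\big(\Q(f,f_1)+\Q(f_1,f)\big)+O(\delta^2)
\]
in $\|\cdot\|_\gamma$. Hence $h$ solves the equation of Lemma \ref{lem:linear} with $g_1=F_1$ and $g_2=\tilde f$. Using \eqref{eq:P} for the initial value, its data are
\begin{align*}
d=3:&\qquad h^0=O(\eps^2),&\Sigma(s)&=\cC[\Gamma']+\eps\,\cC\big[\cG_{s/\eps}[f]-\cG_\infty[f]\big]+O(\eps^2),\\
d=2:&\qquad h^0=O(\eps),&\Sigma(s)&=\cC[\Gamma']+\eps\,\cC\big[\cG_{s/\eps}[f]-L\,\cR[f]\big]+O(\eps).
\end{align*}

\textit{Step 3: Two dimensions.}
By Lemma \ref{lem:tube}, $L^{-1}\cG_{s/\eps}[f(s)]$ is bounded. By Lemma \ref{lem:ring}(ii), it tends to $\cR[f(s)]$ for each $s>0$. With Proposition \ref{prop:contact}, this gives $\int_0^T\|\Sigma\|_\gamma\,ds=o(\eps L)$. Lemma \ref{lem:linear} completes the proof of Theorem \ref{th:2}.

\textit{Step 4: Three dimensions.}
By Lemma \ref{lem:tube}, the middle term of $\Sigma$ has norm at most $C\min(\eps,\eps^2/s)$. With Proposition \ref{prop:contact}, this gives $\int_0^T\|\Sigma\|_\gamma\,ds\le C\eps^2L$. Lemma \ref{lem:linear} then proves \eqref{eq:main3}.

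By Lemma \ref{lem:ring}(ii), the same middle term equals $-\eps^2s^{-1}(\cK[f(s)]+o(1))$ as $s/\eps\to\infty$. By \eqref{eq:Kcont}, for fixed $t>0$ its contribution to $h(t)$ is
\[
-\eps^2\int_\eps^t\St_{t-s}\cK[f(s)]\,\frac{ds}s+o(\eps^2L)=-\eps^2L\,\St_t\cK[f^0]+o(\eps^2L).
\]
The terms linear in $h$ contribute $O(t\eps^2L)$, by \eqref{eq:main3} and \eqref{eq:bil}. The other terms contribute $O(t\eps^2L)+o(\eps^2L)$, by Proposition \ref{prop:contact}. This proves \eqref{eq:log3}.
\end{proof}

\appendix
\section{Geometric Change of Variables}

We recall Carleman's representation \cite{Car}. For $d=3$ it is \cite[Lemma A.1]{Qi}.

\begin{lemma}\label{lem:carleman}
Fix $v$. On the set where $B=\nu\cdot(v_*-v)>0$,
\[
B\,d\nu\,dv_*=|v'-v|^{2-d}\,d\pi(v_*')\,dv'=\frac{|v'-v|^{3-d}}{|v_*'-v|}\,d\pi(v')\,dv_*' .
\]
In the second expression $v_*'$ ranges over $v+(v'-v)^\perp$. In the third, $v'$ ranges over $v+(v_*'-v)^\perp$.
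\end{lemma}
\begin{proof}
Write $v_*-v=B\nu+q$ with $q\perp\nu$. Then $v'=v+B\nu$, $v_*'=v+q$ and $dv_*=dB\,d\pi(q)$. Polar coordinates give $dv'=B^{d-1}dB\,d\nu$, which proves the first identity. For the second, the coarea formula shows that both $|v'-v|^{-1}d\pi(v_*')\,dv'$ and $|v_*'-v|^{-1}d\pi(v')\,dv_*'$ equal $\delta_0\big((v'-v)\cdot(v_*'-v)\big)\,dv'dv_*'$.
\end{proof}

\end{document}
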